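\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title[Non-integrability and the Bernoulli property]{On the Bernoulli property for non-integrable Kolmogorov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

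\begin{document}

\begin{abstract}
We prove that a $C^\infty$ volume preserving Kolmogorov diffeomorphism of a closed manifold is Bernoulli, unless typical short paths along its stable and unstable manifolds are confined to hypersurfaces up to every order. Neither partial hyperbolicity nor a rate of mixing is assumed, and the zero Lyapunov exponent may have any multiplicity.

In particular, in dimension three the stable and unstable laminations of a Kolmogorov diffeomorphism which is not Bernoulli are jointly integrable to infinite order. In every dimension, H\"ormander's bracket condition makes the two properties equivalent.
\end{abstract}

\maketitle

\section{Introduction}

Every Bernoulli system is Kolmogorov. The converse fails, and Katok \cite{Katok} showed that it fails for smooth volume preserving diffeomorphisms. Further smooth examples are due to Rudolph \cite{Rud} and, in dimension four, to Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV}. In the other direction Pesin \cite{Pesin}, using the method of Ornstein and Weiss \cite{OW}, proved that the two properties are equivalent when no Lyapunov exponent vanishes. The problem is therefore to understand what decides between them in the presence of zero exponents.

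The equivalence is known for several classes of such systems. Ponce, Tahzibi and Var\~ao \cite{PTV} proved it for derived from Anosov diffeomorphisms of $\mathbb T^3$ under an absolute continuity hypothesis, and Kanigowski \cite{Kan} for homogeneous systems. For recent results on skew products see \cite{DQ,Dou}. The most general criterion is due to Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR}, who showed that exponential mixing implies the Bernoulli property.

The examples of \cite{Katok,Rud,KRV} have a geometric feature in common. They are skew products $(x,y)\mapsto(Ax,\varphi_{\tau(x)}y)$, where $\varphi$ is a flow on a manifold of dimension at least two. A short path along stable and unstable leaves therefore stays in a submanifold of positive codimension, namely the product of the base with a piece of an orbit of $\varphi$. We prove that every smooth example has this feature, in infinitesimal form.

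\subsection{Statement of results}

Throughout, $f$ is a $C^\infty$ diffeomorphism of a closed manifold $M$ of dimension $d$, preserving a smooth probability volume $m$. We write $W^u_\varrho(x)$ and $W^s_\varrho(x)$ for the balls of radius $\varrho$ in the local Pesin manifolds of $x$. The \emph{random $su$-path of size $\varrho$} from $x$ is the sequence $x_0=x,x_1,x_2,\dots$, where $x_{i+1}$ is uniformly distributed in $W^u_\varrho(x_i)$ for even $i$ and in $W^s_\varrho(x_i)$ for odd $i$. By absolute continuity it is well defined for almost every $x$.

\begin{definition}\label{def:int}
A $C^\infty$ function $P$ is \emph{flat of order $N$} at $x$ if, for every $k\ge 0$,
\[
\operatorname{Prob}\big(|P(x_k)|\le\varrho^N\big)\to1\qquad\text{as }\varrho\to0 .
\]
We say that $f$ is \emph{formally integrable} if, for almost every $x$ and every $N$, there is a function $P$ with $dP(x)\neq0$ which is flat of order $N$ at $x$.
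\end{definition}

\begin{maintheorem}\label{A}
Let $f$ be a $C^\infty$ volume preserving Kolmogorov diffeomorphism of a closed manifold. Then $f$ is Bernoulli or formally integrable.
\end{maintheorem}

The alternatives are not exclusive, as ergodic nonhyperbolic automorphisms of tori show. When the zero exponent is simple, the second alternative says that $su$-quadrilaterals close up.

\begin{maintheorem}\label{B}
Let $f$ be as in Theorem \ref{A} and not Bernoulli. Assume that $\dim M=3$ or, more generally, that the zero exponent is simple. Then for almost every $x$ there is $C$ with the following property. If $a\in W^u_\varrho(x)$ and $b\in W^s_\varrho(x)$ are uniformly distributed, then for every $N$
\[
\operatorname{Prob}\Big(\operatorname{dist}\big(W^s_{C\varrho}(a),W^u_{C\varrho}(b)\big)\le\varrho^N\Big)\to1\qquad\text{as }\varrho\to0.
\]
\end{maintheorem}

Let $E^u,E^c,E^s$ be the sums of the Oseledets spaces with positive, zero and negative exponents.

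\begin{maincorollary}\label{C}
Let $f$ be as in Theorem \ref{A}. Suppose that on some open set there are smooth vector fields, taking values in $E^u\oplus E^s$ almost everywhere, whose iterated brackets span the tangent space at one point. Then $f$ is Bernoulli. In particular, this holds if $\dim M=3$ and $f$ preserves a smooth contact structure.
\end{maincorollary}

\subsection{Technical considerations}

As in \cite{DKR}, the Bernoulli property follows once unstable manifolds equidistribute at an exponentially small scale. There this comes from exponential mixing. Here it has to come from the geometry. We improve the scale from $r$ to $r^{1+\eta}$ in time $O(\log 1/r)$, by proving that the holonomies around random $su$-quadrilaterals have a smoothing effect in the center direction.

These holonomies are only H\"older functions of the corners, and they do not commute. To deal with the first difficulty we lift $f$ to a bundle of jets. In normal form coordinates for the lift, the holonomies become polynomial up to any prescribed order. Polynomials on unstable manifolds satisfy a flattening estimate, and this gives Fourier decay (\S\ref{s:poly}). The coefficients of the holonomies generate a Lie algebra of vector fields. If it is not transitive we obtain formal integrability (\S\ref{s:dich}). If it is, the Baker--Campbell--Hausdorff formula turns Fourier decay into smoothing (\S\ref{s:smooth}).

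Several ideas are borrowed. The use of non-integrability to produce cancellation goes back to Dolgopyat \cite{Dol}. Normal forms were used to measure non-integrability by Tsujii and Zhang \cite{TZ}, and by Eskin, Potrie and Zhang \cite{EPZ}, who prove a dichotomy with joint integrability of high order for partially hyperbolic measures in dimension three. Finite time center-stable plaques come from \cite{BW,DKR}. The passage from flattening to Fourier decay follows Khalil \cite{Kh} and \cite{BKK}, and our proof of flattening is in the spirit of Hochman \cite{Ho}. Swapping increments of a nilpotent random walk is used in \cite{DH}. In \S\ref{s:dich} we adapt arguments of Nagano \cite{Na} and Journ\'e \cite{Jo}.

\subsection{Relation with accessibility}

It is asked in \cite{DKR} whether every accessible volume preserving partially hyperbolic diffeomorphism is Bernoulli; see also the question of Burns recalled in \cite{PTV}. We do not settle this question. Accessibility may use exceptional paths, while Definition \ref{def:int} sees only typical ones. For $C^\infty$ center bunched maps, which are Kolmogorov by \cite{BW}, Theorem \ref{A} shows that a counterexample would have to be both accessible and formally integrable.

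\section{Preliminaries}

From now on $f$ is Kolmogorov. Hence all its powers are ergodic, and $E^u$ and $E^s$ are nontrivial. Let $d_u,d_c,d_s$ be the dimensions of the three bundles. By \cite{Pesin} we may assume $d_c\geq1$.

\subsection{The Very Weak Bernoulli property}

A finite partition $\mathcal A$ is \emph{Very Weak Bernoulli} (VWB) if for every $\delta>0$ there is $T_0$ with the following property. For $T_2\ge T_1\ge T_0$, $l\geq1$ and $\delta$-almost every atom $A$ of $\bigvee_{T_1}^{T_2}f^i\mathcal A$, there is a coupling of $m(\cdot|A)$ and $m$ for which the expected proportion of times $1\le i\le l$ when the two orbits lie in different elements of $\mathcal A$ is at most $\delta$.

If all finite partitions with piecewise smooth boundary are VWB, then $f$ is Bernoulli. Moreover $f$ is Bernoulli if one of its powers is \cite{O,OW}. Passing to a power, we assume that \emph{all nonzero exponents have absolute value greater than $4$}.

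\subsection{Regular points}

We use standard Pesin theory \cite{BP}. A positive measurable function $F$ is \emph{tempered} if $\log F(f^nx)=o(|n|)$ almost everywhere. If $\log F\circ f-\log F$ is bounded on one side by an integrable function, then it is integrable and $F$ is tempered.

Our arguments involve countably many tempered functions, Oseledets splittings and Birkhoff averages for powers of $f$. A \emph{Pesin set} is a compact set $G$ of typical points on which each of these functions is bounded and each of the corresponding limits is uniform. Its measure can be taken arbitrarily close to $1$. Given $G$, a constant $C_*$ and a large integer $n$, we call a point \emph{regular} if it lies in $f^tG$ for some $|t|\le C_*n$. We put
\[
\rho=e^{-n},
\]
and write $A\lesssim B$ if $A\le e^{o(n)}B$ uniformly over regular points. The choices of $G$ and $C_*$ affect the terms $o(n)$ and how large $n$ must be, but no exponential rate. So they can be made last. The letter $c$ denotes small positive rates.

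Along a regular orbit, for times $0\le j=O(n)$, we have
\[
\|Df^j|E^s\|\lesssim e^{-4j},\qquad\|Df^{-j}|E^u\|\lesssim e^{-4j},\qquad\|Df^{\pm j}|E^c\|\lesssim1 ,
\]
and the angles between the bundles are $\gtrsim1$. The local stable and unstable manifolds have size $\gtrsim1$. They have $C^j$ bounds $\lesssim 1$, and the logarithms of the conditional densities of $m$ on them have Lipschitz constant $\lesssim1$. We also use the following \emph{return principle}: a regular point visits a prescribed set of positive measure within time $o(n)$, both forwards and backwards.

Embed $M$ in a Euclidean space and choose linear maps $u,z,s$ from it to $\R^{d_u},\R^{d_c},\R^{d_s}$. For almost every choice, each subfamily of $(du,dz,ds)$ is invertible on the corresponding sum of $E^u,E^c,E^s$, and the inverse has log-integrable norm. This follows from Fubini's theorem. These norms are then tempered. Thus $(u,z,s)$ are coordinates near regular points, with bounds $\lesssim1$.

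\subsection{Foliated plaques}

\begin{lemma}\label{l:bvp}
Let $\eps>0$, let $y$ be regular, and let $\eps n\le k=O(n)$. Each of the maps
\[
w\mapsto\big(u(f^kw),z(w),s(w)\big),\qquad w\mapsto\big(u(f^kw),z(f^kw),s(w)\big)
\]
is injective on the set of points whose orbits stay $e^{-\eps n}$-close to that of $y$ up to time $k$. They have local inverses $\Psi$ and $\Psi'$ on the $e^{-\eps n}$-balls about the images of $y$. For $0\le i\le k$, the maps $f^i\Psi$ and $f^i\Psi'$ have $C^j$ norm $\lesssim1$ for every $j$. Moreover
\[
|\partial_1\Psi|\lesssim e^{-4k},\qquad|\partial_3(f^i\Psi')|\lesssim e^{-4i}.
\]
\end{lemma}

\begin{proof}
In exponential charts along the orbit of $y$, send a sequence $(w_i)_{0\le i\le k}$ to
\[
\big((f(w_i)-w_{i+1})_i,\ u(w_k),\ z(w_0),\ s(w_0)\big).
\]
In the supremum norm, the derivatives of this map are bounded independently of $k$. Its linearization is inverted by summing the $E^c\oplus E^s$ component forwards and the $E^u$ component backwards. The boundary conditions couple the two sums through a factor $\lesssim e^{-4k}$, so the inverse has norm $\lesssim1$. The inverse function theorem gives $\Psi$, its bounds and the injectivity.

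The same inversion works in the norm $\max_i e^{4(k-i)}|v_i|$, and it is stable under exponentially small perturbations of the coefficients. This bounds $\partial_1\Psi$. For $\Psi'$, sum the center component backwards and use the weights $e^{4i}$.
\end{proof}

We call $\Psi(a,\cdot,\cdot)$ a \emph{$cs$-plaque of length $k$}. Its \emph{leaves} are the level sets of $z\circ f^k$ in it. The plaque is a graph $u=U(z,s)$. Its leaves are the level sets of a \emph{label} $\zeta(z,s)$, normalized by $\zeta(z,s_0)=z$ for a chosen $s_0$. The $cu$-plaques and their leaves are defined symmetrically, using $f^{-1}$.

Suppose that the orbits of two regular points stay $e^{-\eps n}$-close up to time $k$. Take plaques of lengths at least $k$ through them. Then for every $j$, on a common exponentially small domain,
\begin{equation}\label{e:close}
\|(U,\zeta)-(U',\zeta')\|_{C^j}\lesssim e^{-4k}.
\end{equation}
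Indeed, both plaques lie in the image of $\Psi$, and $(u,z)\circ f^k$ varies by $\lesssim e^{-4k}$ along their leaves. So Lemma \ref{l:bvp} gives the case $j=0$, and interpolation gives the others. In the same way, near $y$ the stable manifold of $y$ lies within distance $\lesssim e^{-4k}$ of the leaf through $y$.

Fix an integer $N$, which will be large. By \eqref{e:close}, the Taylor polynomials of degree $N$ of $(U,\zeta)$ at $y$, with $s_0=s(y)$, converge as $k\to\infty$. Let $p^+(y)$ be the vector formed by the coordinates of $y$ and the limit coefficients. It defines a \emph{polynomial $cs$-plaque}, whose $N$-jet is equivariant under $f$. Define $p^-(y)$ from the $cu$-plaques. Points at distance $e^{-t}$ stay $e^{-t/2}$-close for a time proportional to $t$. Hence there is $\theta>0$, independent of $N$, such that for regular points and any fixed $\eps>0$
\begin{equation}\label{e:holder}
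d(y,y')\le e^{-\eps n}\quad\Longrightarrow\quad|p^\pm(y)-p^\pm(y')|\lesssim e^{-\theta\eps n}.
\end{equation}

Let $\delta=e^{-\eps n}\geq e^{-4k}$. On the set of points whose orbits stay within distance $\lesssim\delta$ of that of $y$ up to time $k$, the exterior product of the differentials of the components of $u\circ f^k$ equals
\begin{equation}\label{e:dist}
\Theta(y)\,\big(\omega_y+O(\delta^{1/2})\big).
\end{equation}
Here $\Theta(y)$ is a positive number and $\omega_y$ is a unit $d_u$-form with kernel $E^c_y\oplus E^s_y$. This is bounded distortion: by Lemma \ref{l:bvp} the tangent planes of the iterated plaques are $\lesssim\delta$ apart, so the logarithm of each of the $k$ transverse Jacobians varies by $\lesssim\delta$.

It follows that sliding along plaques, between two nearby disks whose tangent planes are exponentially close to $E^u_y$, has Jacobian $1+O(e^{-cn})$. Sliding is injective, because two plaques of the same length which meet coincide.

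\subsection{Smoothing and matching}

Choose finitely many divergence free vector fields spanning $TM$. Let $\tau_v$ be the composition of their flows for the times $v=(v_i)$. Let $\kappa$ be a smooth probability density supported in the unit ball, with $\kappa(0)>0$. Put
\[
P_r\nu=\int(\tau_{rv})_*\nu\;\kappa(v)\,dv .
\]
The operator $P_r$ is a contraction of $L^2(m)$. Its kernel is $O(r^{-d})$, has derivative $O(r^{-d-1})$, and is supported within distance $Cr$ of the diagonal. It is at least $r^{-d}/C$ within distance $r/C$.

\begin{lemma}\label{l:match}
Let $\delta$ and $k$ be as in \eqref{e:dist}. Let $\Omega$ be a measurable set, each point of which lies on the local unstable manifold of a regular point and follows it $\delta$-closely up to time $k$. For $|v|\le\delta$ there is an injective map $h_v\colon\Omega\to M$ with the following properties. It moves points along unstable manifolds by $\lesssim|v|$, it has Jacobian $1+O(\delta^{1/3})$ with respect to $m$, and
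\[
d(f^i\tau_vh_vw,f^iw)\lesssim|v|\qquad(0\le i\le k).
\]
\end{lemma}

\begin{proof}
Let $h_vw$ be the point near $w$, on its unstable manifold, such that $\tau_vh_vw$ lies on the $cs$-plaque of length $k$ through $w$. Two points with the same image lie on the same plaque and on the same local unstable manifold, so they are equal. The Jacobian along leaves is controlled by \eqref{e:dist}, and the conditional densities of $m$ are almost constant at this scale. The last estimate is Lemma \ref{l:bvp}.
\end{proof}

\section{Polynomials on unstable manifolds}\label{s:poly}

Every statement of this section has a stable counterpart, obtained from $f^{-1}$ and $p^-$.

\subsection{The lifted system}

The $N$-jet of a foliated plaque at $y$ determines a flag in the space of $N$-jets of functions at $y$: the jets vanishing on the plaque, inside the jets constant on its leaves. Flags with these dimensions form a compact manifold $\tilde M$, on which $f$ induces a $C^\infty$ diffeomorphism $\tilde f$. Let $\iota(y)$ be the flag of $p^+(y)$, so that $\iota f=\tilde f\iota$.

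The entries of $p^+$ are affine coordinates of the flag. For regular $y$ they extend to smooth functions on an $e^{-o(n)}$-neighborhood of $\iota(y)$, with $C^j$ bounds $\lesssim1$. By \eqref{e:holder}, $\iota$ maps almost all of $W^u(x)$ into the unstable manifold $\tilde W^u(\iota x)$ of $(\tilde f,\iota_*m)$.

We use the normal form theorem of Kalinin and Sadovskaya \cite[Theorem 2.5]{KS}. It provides a measurable family of diffeomorphisms $\Phi_x\colon\tilde W^u(\iota x)\to T_{\iota x}\tilde W^u$, as smooth as we wish, with $\Phi_x(\iota x)=0$. The maps $\Phi_{fx}\tilde f\Phi_x^{-1}$ are sub-resonance polynomials. Up to translations, so are the maps $\Phi_y\Phi_x^{-1}$ for points on the same leaf. If each Oseledets coordinate is given its exponent as a weight, this means that these maps preserve the space of polynomials of weighted degree at most $w$, for each $w$.

Let $\cU_x$ be the space of functions $Q\circ\Phi_x\circ\iota$ on $W^u(x)$, modulo null sets, where $Q$ has weighted degree at most $w$. It is finite dimensional, contains the constants and depends only on the leaf. It satisfies $\cU_{fx}\circ f=\cU_x$.

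Take an increasing generating partition subordinate to $\tilde W^u$, with relatively compact atoms \cite{LS}, and let $\xi$ be its pullback by $\iota$. Almost every unstable leaf of $f$ is, modulo a null set, a countable union of atoms. So the conditional measures of $\xi$ are normalized restrictions of the usual leafwise measures.

The atom of $f^{-n}\xi$ containing $x$ is the \emph{cell} $I_n(x)=I^u_n(x)$. For a cell $I$ we write $m_I$ for its conditional measure and $\|h\|_I$ for the essential supremum of $|h|$ on $I$. After removing a null set from $M$, this is the actual supremum for all $h\in\cU_x$.

Let $\lambda^u$ be the sum of the positive exponents of $f$. For regular $x$ the return principle gives
\begin{equation}\label{e:cell}
\operatorname{vol}I_n(x)=e^{-\lambda^un+o(n)},\qquad\diam f^iI_n(x)\lesssim e^{-4(n-i)}\quad(|i|\le n).
\end{equation}
It also shows that the density of $m_{I_n(x)}$ varies by a factor $\lesssim1$.

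\begin{lemma}\label{l:U}
The following hold almost everywhere.
\begin{enumerate}
\item[(a)] A nonzero element of $\cU_x$ vanishes only on a null set of the leaf.
\item[(b)] For the norms $\|\cdot\|_{\xi(x)}$, the cocycle $\cU_x\to\cU_{fx}$ and its inverse are log-integrable. Its exponents modulo constants are negative.
\item[(c)] If $w$ is large and $x$ is regular, every monomial of degree at most $N$ in $p^+$ agrees on $I_n(x)$ with an element of $\cU_x$ up to $\rho^{3N}$. For fixed $x$ this element can be taken independent of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The dimension of the space of elements vanishing on $\xi(x)$ is monotone along orbits, hence constant. So such an element vanishes on all the sets $f^n\xi(f^{-n}x)$. These exhaust the leaf, so the element is zero.

By compactness of the unit sphere, $b(x)=\sup_{h\neq0}m_{\xi(x)}(h=0)$ is then less than $1$. If some $h\ne0$ vanished on a set of positive measure, martingale convergence would give $b(f^ny)\to1$ for almost every $y$ in this set. This contradicts recurrence.

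(b) A polynomial is determined by a jet of bounded order at $\iota x$. So the cocycle is a measurable subquotient of a jet cocycle of $\tilde f$. For suitable measurable norms, it and its inverse are therefore bounded.

For the supremum norms the cocycle is a contraction. The logarithm of its determinant is nonpositive and cohomologous to a bounded function, so it is integrable. This controls the inverse. Modulo constants the norms of the iterates tend to zero, because the lifted cells shrink. The subadditive ergodic theorem then shows that the exponents are negative.

(c) Let $\tilde\chi>0$ be the smallest positive exponent of $\tilde f$. In normal form coordinates the lifted cell has diameter $\lesssim e^{-\tilde\chi n}$. Take a Taylor polynomial of degree greater than $4N/\tilde\chi$ in these coordinates. The return principle makes the estimate uniform over regular points.
\end{proof}

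We fix $w$ as in (c).

\subsection{Non-concentration and flattening}

\begin{lemma}\label{l:remez}
For every $\delta>0$ there is $c>0$ such that, for regular $x$, $I=I_n(x)$ and $0\ne h\in\cU_x$,
\[
m_I\{y\text{ regular}:\ |h(y)|\le e^{-\delta n}\|h\|_I\}\le e^{-cn}.
\]
\end{lemma}

\begin{proof}
Given an integer $L$, a cell $J$ and $h\neq0$, \emph{mark} those subcells $L$ levels below $J$ on which $\inf|h|\le\|h\|_J/L$. Call an atom of $\xi$ good if, for every $h\ne0$, its marked subcells have conditional measure at most $1/100$. We can choose $L$ so that the good atoms have total measure greater than $0.9$. This follows from Lemma \ref{l:U}(a), compactness of the unit sphere, and the shrinking of cells.

By Lemma \ref{l:U}(b) there is $\delta'>0$ such that $\|h\|_{I_j(y)}\ge e^{-\delta n/2}\|h\|_I$ for regular $y\in I$ and $n\le j\le n+\delta'n$. Consider the $q=\lfloor\delta'n/L\rfloor$ levels $j=n,n+L,\dots$. For regular $y$, the atom $\xi(f^jy)$ is good for at least half of them. If moreover $|h(y)|\le e^{-\delta n}\|h\|_I$, then $I_{j+L}(y)$ is marked at each of these levels. By successive conditioning, the measure of such points is at most $2^q100^{-q/2}$.
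\end{proof}

\begin{lemma}\label{l:flat}
For all $\delta,C_1>0$ there is $c>0$ with the following property. Let $x$ be regular, let $I=I_n(x)$, and let $|\omega|\le1$ be a function supported on the regular points of $I$. Then the set
\[
\Big\{h\in\cU_x:\ \osc_Ih\le e^{C_1n},\ \Big|\int e^{ih}\omega\,dm_I\Big|\ge e^{-cn}\Big\}
\]
is covered by $e^{\delta n}$ sets of diameter at most $1$ for the seminorm $\osc_I$.
\end{lemma}

\begin{proof}
Let $V$ be the dual of $\cU_x/\R$, and let $e(y)\in V$ be the functional $h\mapsto h(y)-h(x)$. For a cell $J$ let $B_J$ be the closed convex hull of $e(J)-e(J)$. It is the unit ball dual to $\osc_J$. Let $\cD_J$ be a tiling of $V$ by parallelepipeds comparable to $B_J$.

Normalize Lebesgue measure by $|B_I|=1$. Put $t=e^{-(C_1+1)n}$ and $S^+=S+tB_I$. The main point is the following.

\smallskip
\noindent\emph{Claim. For every $\delta'>0$ there is $c>0$ such that, for bounded $S\subset V$ with $|S|>0$,}
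\[
\int_{y\text{ regular}}|S\cap(S-e(y))|\,dm_I\ge2e^{-cn}|S|\quad\Longrightarrow\quad|S^+|\ge e^{-\delta'n}.
\]

We write $H$, $\mathrm I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. The constants $C_0$ depend only on $\dim V$.

\smallskip
\emph{Step 1: one scale.} For an atom $J$ of $\xi$ and $y\in J$ write $J_l=I_l(y)$. Put
\[
g_L(J)=\int\log\frac{|B_J|}{|B_{J_L}|}\,dm_J.
\]
We show that the following holds for almost every $J$, every $L$, and all large $L'$. If a random pair $(y,\Xi)\in J\times V$ satisfies
\begin{equation}\label{e:info}
\mathrm{KL}(J_{L'}\,\|\,m_J)+\mathrm I(\Xi;J_{L'})+\mathrm I(\Xi+e(y);J_{L'})\le1/L',
\end{equation}
then
\begin{equation}\label{e:gain}
H\big(\cD_{J_L}(\Xi)\mid\cD_J(\Xi),J_L\big)\ge g_L(J)-C_0 .
\end{equation}

Take a sequence of such pairs with $L'\to\infty$. Let $\mu$ and $\mu'$ be the laws of $\Xi$ and $\Xi+e(y)$. By Pinsker's inequality, conditioning on most values of $J_{L'}$ changes these laws by $o(1)$ in total variation. Also the diameter of $e(J_{L'})$ tends to zero in probability. So for every integrable $\gamma$,
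\[
\|\mu*\gamma*\delta_{e(y)}-\mu'*\gamma\|_1\to0\qquad\text{in $m_J$-probability.}
\]
By equicontinuity, the same convergence holds at every point of the support of $e_*m_J$.

The vectors $v$ with $\|\mu*\gamma*\delta_v-\mu*\gamma\|_1\to0$ form a closed subgroup of $V$, which contains the differences of points of this support. If the subgroup were proper, some nonconstant element of $\cU_x$ would be integer valued on $J$. This contradicts Lemma \ref{l:U}(a). So the subgroup is $V$.

Take $\gamma$ uniform on $B_{J_L}$. Then $\mu*\gamma$ is asymptotically unchanged by convolution with the uniform measure on $B_J$. Convolution with $\gamma$ changes the entropies of $\cD_J$ and $\cD_{J_L}$ by $O(1)$. Hence eventually
\[
H_\mu(\cD_{J_L}|\cD_J)\ge\log(|B_J|/|B_{J_L}|)-C_0.
\]
The law of $\Xi$ given $J_L$ is close to $\mu$, so Fatou's lemma gives \eqref{e:gain}.

\smallskip
\emph{Step 2: proof of the Claim.} Let $y$ have law $m_I$, conditioned to be regular and to satisfy $|S\cap(S-e(y))|\ge e^{-cn}|S|$. Given $y$, let $\Xi$ be uniform on this intersection. Each of $\mathrm{KL}(y\|m_I)$, $\mathrm I(\Xi;y)$ and $\mathrm I(\Xi+e(y);y)$ is at most $cn$. For the last two, compare with the uniform law on $S$.

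Write $I_j=I_j(y)$. By Lemma \ref{l:U}(b) there are constants $C_2$ and $\lambda$ such that, for $n_1=n+C_2n+O(1)$,
\[
B_{I_{n_1}}\subset tB_I,\qquad|B_{I_{n_1}}|=e^{-\lambda C_2n+o(n)},\qquad\int g_L\,dm=L\lambda .
\]
Put $h_j=H(\cD_{I_j}(\Xi)|I_j)$. Each tile of $\cD_{I_{j+L}}$ meets boundedly many tiles of $\cD_{I_j}$. Therefore
\[
h_{j+L}\ge h_j+H\big(\cD_{I_{j+L}}(\Xi)\mid\cD_{I_j}(\Xi),I_{j+L}\big)-C_0-\mathrm I(\Xi;I_{j+L}|I_j).
\]

Choose $L'$ and a bounded function $0\le g\le g_L$ of the atom, with mean at least $L\lambda-1$, supported on atoms for which Step 1 holds with this $L'$. Consider the left sides of \eqref{e:info} for the pair conditioned on $I_j$, with $j=n,n+L,\dots,n_1$. By the chain rule, their expected sum is at most $3L'cn$. So for small $c$ they exceed $1/L'$ for an arbitrarily small expected proportion of the levels.

Sum over the levels, using \eqref{e:gain} and the Birkhoff averages of $g$ along regular orbits. We get
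\[
h_{n_1}\ge C_2n(\lambda-C_0/L)-cn .
\]
On the other hand $\Xi\in S$, so $h_{n_1}\le\log|S^+|+\lambda C_2n+o(n)$. Taking first $L$ large and then $c$ small proves the Claim.

\smallskip
\emph{Step 3: convolution powers.} Let $\alpha$ be the image under $e$ of the restriction of $m_I$ to the regular points. Let $F_k$ be the convolution of $\alpha^{*k}$ with the uniform density on $tB_I$. Fix a small $c'>0$. There is $k\ge1$, bounded independently of $n$, such that either $\|F_k\|_2\le1$ or $\|F_{k+1}\|_2\ge e^{-c'n}\|F_k\|_2$.

In the second case, pigeonholing gives dyadic level sets $S_1=\{F_k\approx a_1\}$ and $S_2=\{F_{k+1}\approx a_2\}$ with
\[
a_1a_2\langle1_{S_2},1_{S_1}*\alpha\rangle\gtrsim e^{-2c'n}\|F_k\|_2^2 .
\]
The inner product is at most $\min|S_i|$. Also $a_i^2|S_i|\lesssim\|F_k\|_2^2$ and $a_i|S_i^+|\lesssim1$. It follows that $S=S_1\cup S_2$ satisfies the hypothesis of the Claim with $c=5c'$, and that $|S^+|\lesssim e^{4c'n}\|F_k\|_2^{-2}$. So in both cases $\|F_k\|_2^2\le e^{\delta n/2}$, provided that $c'$ is small.

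By Plancherel's theorem, the integral of $|\int e^{ih}\omega\,dm_I|^{2k}$ over the ball $\osc_Ih\le2e^{C_1n}$ in $\cU_x/\R$ is $O(e^{\delta n/2})$. The function $h\mapsto|\int e^{ih}\omega\,dm_I|$ is $1$-Lipschitz for $\osc_I$. Chebyshev's inequality now gives the lemma.
\end{proof}

\subsection{Fourier decay}

Given $\eps_1>0$, we call a probability measure \emph{$u$-fat} if it is carried by the regular points of a cell $I=I^u_n(x)$ and is at most $e^{\eps_1n}m_I$. We define \emph{$s$-fat} measures in the same way.

\begin{proposition}\label{p:decay}
For every $\delta>0$ there are $c,\eps_1>0$ with the following property. Let $\alpha$ be $u$-fat and $\beta$ be $s$-fat. Let $p,p',q$ be independent, with laws $p^+_*\alpha$, $p^+_*\alpha$ and $p^-_*\beta$. Let $F(p,p',q)$ be a real polynomial of degree at most $N$, with coefficients at most $\rho^{-2N}$. Assume that $F$ vanishes when $p=p'$, and when $q$ equals a given point of $\supp p^-_*\beta$. If $\|F\|_{L^\infty}\ge e^{\delta n}$, then
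\[
|\E\, e^{iF}|\le e^{-cn}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:U}(c) we may replace $F$, up to an error $\rho$, by a function $F(a,a',b)$ which belongs to $\cU$ in each variable. Let $c_1$ be given by Lemma \ref{l:remez} for $\delta/3$.

Choose $a_0,b_0$ with $\sup|F(a_0,\cdot,b_0)|\ge e^{\delta n}/2$. For $a'$ outside a set of $\alpha$-measure $e^{(\eps_1-c_1)n}$ we have $|F(a_0,a',b_0)|\ge e^{\delta n/2}$. Fix such an $a'$ and put $h_b=F(\cdot,a',b)$.

By the vanishing assumptions, the function $b\mapsto h_b(a_0)-h_b(a')$ has oscillation at least $e^{\delta n/2}/2$. By Lemma \ref{l:remez}, it belongs to any given interval of length $2$ with probability at most $e^{(\eps_1-c_1)n}$. The same bound therefore holds for the probability that $h_b$ belongs to a given set of diameter $1$.

Apply Lemma \ref{l:flat} with $c_1/3$ in place of $\delta$, and call $c_2$ the resulting rate. We get $|\int e^{ih_b}d\alpha|\le e^{(\eps_1-c_2)n}$, except with probability $e^{(\eps_1-2c_1/3)n}$. It remains to take $\eps_1$ small.
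\end{proof}

\section{A dichotomy for the center holonomies}\label{s:dich}

\subsection{Holonomy vector fields}

A $cs$-plaque and a nearby $cu$-plaque meet along a $d_c$-dimensional manifold, which is transverse to the leaves in each of them. This identifies their spaces of leaves.

Let $x$ be regular. Identify the leaf space of the polynomial plaque $p^-(x)$ with a neighborhood of $0$ in $\R^{d_c}$, the leaf of $x$ being $0$. For $p,p'$ near $p^+(x)$ and $q$ near $p^-(x)$, the chain of identifications
\[
p^-(x)\to p\to q\to p'\to p^-(x)
\]
defines a local diffeomorphism $\cH(p,p',q)$ of $\R^{d_c}$. It is smooth in all variables, with bounds $\lesssim1$. It is the identity if $p=p'$ or if $q=p^-(x)$.

The series $\sum_{j\ge1}(-1)^{j-1}(\cH^*-1)^j/j$ defines the formal logarithm of $\cH$. Let $X_x(p,p',q)$ be its Taylor polynomial of degree $N$ in all the variables, at the point $(p^+(x),p^+(x),p^-(x);0)$. This is a polynomial vector field depending polynomially on $(p,p',q)$, with coefficients $\lesssim1$. It vanishes if $p=p'$ or $q=p^-(x)$. At distance $\delta\le e^{-\eps n}$ from the base point,
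\begin{equation}\label{e:exp}
|\exp X_x-\cH|\lesssim\delta^{N}.
\end{equation}
For points $a,a',b$ we abbreviate $X_x(p^+(a),p^+(a'),p^-(b))$ to $X_x(a,a',b)$.

These fields are \emph{natural} in the following sense. Suppose that all the jets lie within distance $\lesssim\rho$ of those of $x$. Replace $x,a,a',b$ by points at distance $\lesssim\rho$ which have the same plaques up to $\rho^N$, or move all of them by $f^j$ with $j=o(n)$. Then on the ball of radius $\rho^{1/3}$ the fields change by a common conjugacy with bounds $\lesssim1$, plus an error $\lesssim\rho^{N/3-i}$ in $C^i$. Indeed this is true of $\cH$, and up to such an error $X_x$ is given by the first $N$ terms of the series.

\begin{definition}\label{d:span}
We say that $f$ is \emph{$K$-spanning}, for the chosen $N$, if there is $\eps_1>0$ such that the following holds for large $n$. Let $x$ be regular. Let $A\subset I^u_n(x)$ and $B\subset I^s_n(x)$ be sets of regular points, of conditional measure at least $e^{-\eps_1n}$. Then every constant unit vector field is approximated within $\rho^{1/4}$, on the ball of radius $\rho^{1/3}$, by a sum $\sum t_iY_i$ with $\sum|t_i|\le\rho^{-K}$. Here each $Y_i$ is a bracket of length at most $K$ of fields $X_x(a,a',b)$ with $a,a'\in A$ and $b\in B$.
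\end{definition}

\begin{proposition}\label{p:dich}
For every $N_0$ there is $K$ such that, for every sufficiently large $N$, one of the following holds.
\begin{enumerate}
\item[(i)] $f$ is $K$-spanning.
\item[(ii)] For every Pesin set $G$ and almost every $x\in G$ there is a submanifold $\cL\ni0$ of $\R^{d_c}$, of positive codimension, with the following property. For $a\in G\cap W^u_\varrho(x)$ and $b\in G\cap W^s_\varrho(x)$, the map $\cH(p^+(a),p^+(x),p^-(b))$ sends the points of $\cL$ of norm $O(\varrho)$ to within $O(\varrho^{N_0})$ of $\cL$.
\end{enumerate}
\end{proposition}

\begin{proof}
There is $c_0>0$, independent of $N$, such that for $x\in G$ and small $\varrho$
\[
G\cap W^u_\varrho(x)\subset I^u_n(x),\qquad n=\lfloor c_0\log(1/\varrho)\rfloor .
\]
Indeed, for small $c_0$, a point of this set is within $\varrho^{1/2}$ of the orbit of $x$ at time $n$. By \eqref{e:holder} the lifted orbits are exponentially close at time $n$, and they approach each other exponentially before that time. So at time $n$ they lie on one local unstable manifold of $\tilde f$. They lie in one atom, because the inner radius of atoms is tempered. The stable analogue holds as well.

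By \eqref{e:holder}, after decreasing $\theta$, the fields $X_x(a,x,b)$ in (ii) are $O(\varrho^\theta)$. Put
\[
K_0=\lceil(N_0+1)/c_0\rceil,\qquad T=\lceil N_0/\theta\rceil+1,\qquad K=(3K_0+4)T^{d_c}.
\]

Take Oseledets bases $(u_i)$ of $\cU_x$ and $(v_j)$ of its stable analogue, with exponents $-\chi_i\le0$ and $-\chi'_j\le0$. By Lemma \ref{l:U}(c) there are polynomial vector fields $Y_{ii'j}$, independent of $n$ and measurable in $x$, such that on the cells of level $n$
\begin{equation}\label{e:expand}
X_x(a,a',b)=\sum u_i(a)u_{i'}(a')v_j(b)\,Y_{ii'j}+O(\rho^N).
\end{equation}
Let $\Gamma$ be the set of those $Y_{ii'j}$ for which $\chi_i,\chi_{i'},\chi'_j\le K_0$. Let $E_l$ be the span of the values at $0$ of the brackets of length at most $T^l$ of elements of $\Gamma$.

\smallskip
\emph{First case: $E_{d_c}=\R^{d_c}$ on a set of positive measure.} Choose a subset $G_0$ of positive measure on which all bounds are uniform. Let $x\in G_0$, and let $A,B$ be as in Definition \ref{d:span}. For small $\eps_1$, Lemma \ref{l:remez} and Oseledets' theorem give
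\[
\sup_A\Big|\sum t_iu_i\Big|\ge e^{-n}\max_i|t_i|e^{-\chi_in}.
\]
By duality, the coordinate $t_i$ is a finite combination of evaluations at points of $A$, with coefficients of total size at most $e^{(\chi_i+1)n}$. The same holds for $B$.

Apply this to each variable in \eqref{e:expand}. Every element of $\Gamma$ is then a combination of fields $X_x(a,a',b)$, with coefficients of total size at most $\rho^{-3K_0-3}$, up to an error $O(\rho^{N-3K_0-3})$. A bounded combination of brackets of elements of $\Gamma$ takes any prescribed unit value at $0$, and it varies by $\lesssim\rho^{1/3}$ on a ball of radius $\lesssim\rho^{1/3}$. For large $N$ this proves the spanning property at $x$, with room to spare. The argument applies equally to cells of level $n+o(n)$. The return principle and naturality extend the property to all regular points. So (i) holds.

\smallskip
\emph{Second case: $E_{d_c}\ne\R^{d_c}$ almost everywhere.} Then $E_l=E_{l+1}\neq\R^{d_c}$ for some $l<d_c$. Choose brackets $Y_1,Y_2,\dots$ of length at most $T^l$ whose values at $0$ form a basis of $E_l$. Let $\cL$ be parametrized by $t\mapsto\exp(t\cdot Y)0$.

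Pull back to $0$, by $\exp(t\cdot Y)$, a field of $\Gamma$ or a coordinate vector of $\cL$. The result is a series in the vectors $\operatorname{ad}(t\cdot Y)^jY'(0)$, where $Y'$ has length at most $T^l$. Its terms with $j<T$ lie in $E_{l+1}=E_l$. Hence the fields of $\Gamma$ are tangent to $\cL$ up to $O(|t|^T)$.

For $n=\lfloor c_0\log(1/\varrho)\rfloor$ the remaining terms of \eqref{e:expand} are $O(\varrho^{N_0})$. So $X_x(a,x,b)$ is tangent to $\cL$ up to $O(\varrho^{N_0})$ on balls of radius $O(\varrho^\theta)$. By \eqref{e:exp}, (ii) holds for large $N$.
\end{proof}

\subsection{Construction of the flat function}

\begin{lemma}\label{l:journe}
In case (ii), for almost every $x$ there is a function with nonzero differential at $x$ which is flat of order $N_0-1$.
\end{lemma}

\begin{proof}
By absolute continuity and the density theorem, for almost every $x\in G$ the set $G$ has density $1$ at $x$ in $W^u(x)$ and in $W^s(x)$. Iterating this with Egorov's theorem, we may also assume that any fixed number of steps of the random path from $x$ lie in $G$ with probability tending to $1$.

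Let $A$ and $B$ be the sets of points of $G$ at distance $O(\varrho)$ from $x$ on its local unstable and stable manifolds. For $a\in A$, let $S_a$ be the union of the leaves of $p^+(a)$ which correspond to $\cL$ under $p^-(x)\to p^+(a)$. For $b\in B$, define $S'_b$ in the same way using $p^-(x)\to p^+(x)\to p^-(b)$. By (ii), $S_a$ and $S'_b$ agree up to $O(\varrho^{N_0})$ along the intersection of their plaques.

\smallskip
\emph{Step 1: these submanifolds lie near one smooth graph.} Take linear coordinates $(u',s',z',z'')$ at $x$, adapted to $E^u$, $E^s$, the tangent space of $\cL$ in $E^c$, and a complement of it in $E^c$. We work in a box of size $\varrho$. There $S_a$ is a smooth graph over $(s',z')$, on which $u'=u_a+O(\varrho^{1+\theta})$. Similarly $S'_b$ is a smooth graph over $(u',z')$, on which $s'=s_b+O(\varrho^{1+\theta})$. The values $u_a$ and $s_b$ fill most of their ranges.

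Suppose that a polynomial $Q(u',s',z')$ of bounded degree is $O(\varrho)$ on the box. Suppose also that $g=z''-Q$ is $O(\Delta)$ on all $S_a$ and $S'_b$, where $\varrho^{N_0}\le\Delta\le\varrho$. We start from $Q=0$ and $\Delta=\varrho$.

Up to $O(\varrho^{N_0})$, the restrictions of $g$ to $S_a$ and $S'_b$ are polynomials $g_a(s',z')$ and $g'_b(u',z')$ of bounded degree. Their gradients are therefore $O(\Delta/\varrho)$. Comparing them on the intersections gives
\[
g_a(s_b,z')=g'_b(u_a,z')+O(\Delta'),\qquad\Delta'=\varrho^\theta\Delta+\varrho^{N_0}.
\]
Choose interpolation nodes $u_{a_i}$ for polynomials of this degree, with Lagrange polynomials $L_i$ bounded on the box. Put $Q_1=\sum L_i(u')g_{a_i}(s',z')$. At each point $(u_a,s_b,z')$, the polynomial $Q_1$ agrees up to $O(\Delta')$ with $g'_b$, and hence with $g_a$. A polynomial of bounded degree is controlled by its values on half of a box. So $z''-Q-Q_1$ is $O(\Delta')$ on all $S_a$ and $S'_b$.

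After boundedly many steps we obtain a polynomial $Q_\varrho$ of bounded degree with error $O(\varrho^{N_0})$. The difference $Q_\varrho-Q_{\varrho/2}$ is $O(\varrho^{N_0})$ on the submanifolds in the smaller box, and hence on the whole of that box. Along dyadic values of $\varrho$, the coefficients of degree less than $N_0$ therefore converge to those of a polynomial $Q$. On the box of size $\varrho$ we have $|Q_\varrho-Q|=O(\varrho^{N_0}\log(1/\varrho))$. Let $P$ be a component of $z''-Q$. Then $dP(x)\ne0$.

\smallskip
\emph{Step 2: the random path follows these submanifolds.} All statements below hold with probability tending to $1$, and up to errors $O(\varrho^{N_0})$.

We have $x_1\in A$, and $W^s_\varrho(x_1)$ lies in $S_{x_1}$. Suppose that $W^s_\varrho(x_i)$ lies in some $S_a$. Slide $x_{i+1}$ to $W^s(x)$ along its $cu$-plaque of length $\lceil N\log(1/\varrho)\rceil$. On $G$ this sliding is injective, and its Jacobian is close to $1$. So the image is a point $b\in B$. By \eqref{e:close}, $x_{i+1}$ and $b$ have the same foliated $cu$-plaque. Thus $x_{i+1}$ lies in $S'_b$, and so does $W^u_\varrho(x_{i+1})$. The next step is symmetric. By induction $|P(x_k)|\le\varrho^{N_0-1}$ for every fixed $k$.
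\end{proof}

\section{Smoothing along the center}\label{s:smooth}

In this section $f$ is $K$-spanning. We put
\[
r=\rho^{2K+8},\qquad N_1=(2K+8)(2d+2)+1,
\]
and we assume that $N\ge10N_1$.

\subsection{Random products of holonomies}

\begin{lemma}\label{l:prod}
There are $\eps_1>0$ and an integer $J$ with the following property. Let $x$ be regular. Let $\alpha$ be $u$-fat and $\beta$ be $s$-fat, carried by points whose jets are within distance $\lesssim\rho$ of those of $x$, and let $p^-(x)\in\supp p^-_*\beta$. Let $\mu$ be the law of $X_x(a,a',b)$ under $\alpha\times\alpha\times\beta$.

Assume that the coordinate fields are approximated within $o(1)$, on the ball of radius $\rho^{1/2}$, by fields $Y_1,\dots,Y_{d_c}$. Assume that each $Y_i$ is a combination, with coefficients of total size $\lesssim\rho^{-K}$, of brackets of length at most $K$ of elements of $\supp\mu$.

Let $X_1,\dots,X_J$ be independent with law $\mu$. Then there is a linear operator $\cK$ such that, on the ball of radius $\rho^{2/3}$,
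\[
\big|\E\,\phi(e^{X_1}\cdots e^{X_J}z)-\cK\phi(z)\big|\le\rho\qquad\text{if }\|\phi\|_{C^1}\lesssim\rho^{-N_1},
\]
and $\|\cK\partial_i\phi\|_2\lesssim\rho^{-K-3}\|\phi\|_2$ for all $\phi$.
\end{lemma}

\begin{proof}
Let $\mathfrak v$ be the space of polynomial vector fields of degree at most $N^2$, and let $D=\dim\mathfrak v$. Let $V\in\mathfrak v$ be the Baker--Campbell--Hausdorff polynomial of order $N$ of the product. Since $|X_i|\lesssim\rho^2$, the product equals $e^V$ up to $\rho^N$.

The main point is the following. There is $c>0$, independent of $J$, such that for $\ell\in\mathfrak v^*$ and $J$ a multiple of $2^N$,
\begin{equation}\label{e:rank}
|\ell|\le\rho^{-N},\quad\max_i|\ell(Y_i)|\ge\rho^{-K-2}\quad\Longrightarrow\quad|\E\,e^{i\ell(V)}|\lesssim e^{-cJn}.
\end{equation}

\emph{Step 1: one increment.} Let $\ell'$ be a functional of norm $\lesssim\rho^{-N-3}$, and put $\|\ell'\|_\mu=\sup_{\supp\mu}|\ell'|$. Proposition \ref{p:decay} gives
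\begin{equation}\label{e:one}
\|\ell'\|_\mu\ge e^{\delta n}\quad\Longrightarrow\quad|\hat\mu(\ell')|\le e^{-c(\delta)n}.
\end{equation}
Let $Z=X-X'$ be the difference of two independent samples of $\mu$. For $H\ge1$, the probability that $|\ell'(Z)|\le H$ is at most $C\int_{-1}^1|\hat\mu(t\ell'/H)|^2dt$. After decreasing $c(\delta)$, we get
\begin{equation}\label{e:small}
\|\ell'\|_\mu\ge e^{\delta n}H\quad\Longrightarrow\quad\operatorname{Prob}(|\ell'(Z)|\le2H)\le e^{-c(\delta)n}.
\end{equation}

We choose $1=\delta_1>\delta_2>\dots>\delta_{N+1}$, with $\delta_{l+1}$ very small in terms of $\delta_l$, $c(\delta_l/N)$, $N$ and $D$. Only the values $\delta=\delta_l/N$ will be used in \eqref{e:one} and \eqref{e:small}. This determines $\eps_1$.

\smallskip
\emph{Step 2: the leading degree.} Let $M_l$ be the supremum of $|\ell|$ over the brackets $[\cdots[X_1,X_2],\dots,X_l]$ with $X_i\in\supp\mu$. The hypothesis of \eqref{e:rank} gives $M_l\ge e^n$ for some $l\le K$. Let $l\le N$ be maximal with $M_l\ge e^{\delta_ln}$. Put $T=e^{\delta_{l+1}n}$ and $c_l=c(\delta_l/N)$.

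Choose a basis of $\mathfrak v$ of maximal determinant from $\supp\mu\cup\{|X|\le\rho^N\}$. The corresponding coordinates have norm at most $\rho^{-N}$, and they are bounded by $1$ on $\supp\mu$. In these coordinates, the terms of $\ell(V)$ of degree greater than $l$ form a polynomial with coefficients $O(T)$.

Expand the exponential of this polynomial, multiplied by a cutoff, as a Fourier integral. The frequencies above $T^2$ contribute less than any power of $\rho$. So, at the cost of a factor $O(T^{2DJ})$, it suffices to estimate
\begin{equation}\label{e:weights}
\E\,e^{i\ell(V_{\le l})}\prod_je^{i\vartheta_j(X_j)},\qquad\|\vartheta_j\|_\mu=O(T^2).
\end{equation}
Here $V_{\le l}$ is the part of $V$ of degree at most $l$. If $l=1$, this expectation is at most $e^{-c_1Jn}$ in modulus, by \eqref{e:one}.

\smallskip
\emph{Step 3: the case $l\ge2$.} Define words by $w_1=1$ and $w_i=w_{i-1}\,i\,w_{i-1}$. Assign classes to the first positions $j$ according to $J_0=2^{-N}J$ consecutive copies of $w_l$. Condition on the remaining $X_j$.

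Apply the Cauchy--Schwarz inequality once for each class. This removes the weights, and every term which does not involve all the classes. So the $2^l$-th power of the modulus of \eqref{e:weights} is at most $\E\,e^{i\Lambda}$. Here $\Lambda$ is the sum, over all choices of one position from each class, of $\ell$ applied to the multilinear Baker--Campbell--Hausdorff term in the differences $Z_j=X_j-X'_j$.

For a position $j$ of class $i$, define $\Lambda_j(Y)$ by the analogous sum, with $Y$ at position $j$ and one difference from each class greater than $i$. This functional depends only on the classes greater than $i$. We have $\Lambda_j=\ell$ in class $l$, and $\Lambda$ is the sum of $\Lambda_j(Z_j)$ over class $1$.

If $i\ge2$, let $j'<j<j''$ be the middle positions of the two adjacent copies of $w_{i-1}$. The only position of class at least $i$ between them is $j$. Interchanging two adjacent arguments of a multilinear Baker--Campbell--Hausdorff term changes it by the term in which they are replaced by their bracket. Therefore
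\begin{equation}\label{e:swap}
\Lambda_{j'}(Y)-\Lambda_{j''}(Y)=\pm\Lambda_j([Y,Z_j]).
\end{equation}

Call a position $j$ of class $i$ \emph{large} if $|\Lambda_j|\ge e^{\delta_lni/l}$ on some bracket $[\cdots[X_1,X_2],\dots,X_i]$ of elements of $\supp\mu$. All the $J_0$ positions of class $l$ are large. If $j$ is large, then by \eqref{e:small} and \eqref{e:swap} one of $j',j''$ is large, except with probability $e^{-c_ln}$ over $Z_j$. Given the higher classes, these exceptional events are independent.

Consequently, except with probability $\lesssim e^{-c_lJ_0n/2^l}$, at least $J_0/2^l$ positions of class $1$ are large. Each of them contributes a factor $|\hat\mu(\Lambda_j)|^2\le e^{-2c_ln}$. So \eqref{e:weights} is $\lesssim e^{-c_lJ_0n/4^l}$ in modulus. By the choice of $\delta_{l+1}$, this proves \eqref{e:rank}.

\smallskip
\emph{Step 4: the operator.} Let $\kappa_0$ be a compactly supported smooth function on $\R^{d_c}$ with $\hat\kappa_0(t)=1+O(|t|^J)$. Put
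\[
\cK\phi(z)=\E\int\phi\big(\exp(V+\rho^{K+3}\,t\cdot Y)z\big)\kappa_0(t)\,dt .
\]
The derivative in $t$ of the argument of $\phi$ is $\rho^{K+3}(\mathrm{Id}+o(1))$, and its second derivative is $O(\rho^{K+3})$. Its derivative in $z$ is close to the identity. Integration by parts in $t$ gives the bound on $\cK\partial_i$.

Now cut off the function $V\mapsto\phi(e^Vz)$ to $|V|\le\rho$ and mollify it at scale $\rho^{N/2}$. This changes the two expressions to be compared by $O(\rho^2)$. The Fourier transform of the resulting function has total mass at most $\rho^{-C}$, with $C$ independent of $J$. Its mass on $|\ell|>\rho^{-N}$ is $O(\rho^2)$.

For each remaining $\ell$, either \eqref{e:rank} applies or $\hat\kappa_0(\rho^{K+3}\ell(Y))=1+O(\rho^J)$. So the first estimate of the lemma holds for large $J$.
\end{proof}

\subsection{The main estimate}

Put $k=Nn$. For nonnegative functions we write $\phi\preceq\bar\phi$ if
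\[
\int_E\phi\le(1+\rho)\int_{E^+}\bar\phi
\]
whenever $E$ is a Borel subset of a $cs$-plaque of length $k$ which follows a regular orbit exponentially closely. Here $E^+$ is the $r^{3/4}$-neighborhood of $E$ in the plaque, and the integrals are taken with respect to the volume of the plaque.

\begin{proposition}\label{p:main}
There is $c_*>0$ with the following property. Every measurable set $\mathcal Y$ of regular points has a subset $\mathcal Y'$, with $m(\mathcal Y\setminus\mathcal Y')\le e^{-c_*n}$, for which the estimate below holds. Let $\hat{\mathcal Y}$ be the set of points whose orbits stay $r^{1/3}$-close to that of a point of $\mathcal Y'$ at all times $|i|\le k$. If $\phi\preceq\bar\phi$ and $\psi$ are nonnegative and have $C^1$ norms at most $r^{-2d-2}$, then
\[
\int_{\hat{\mathcal Y}}(\phi\circ f^{-k})(\psi\circ f^k)\,dm\le\|\bar\phi\|_2\|\psi\|_2+e^{-c_*n}\big(1+\|\phi\|_2+\|\bar\phi\|_2\big)\big(1+\|\psi\|_2\big).
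\]
\end{proposition}

\begin{proof}
Let $\eps>0$ be very small in terms of $1/J$ and of the numbers $\eps_1$ in Definition \ref{d:span} and Lemma \ref{l:prod}. Put $\sigma=e^{-\eps n}$. We obtain $\mathcal Y'$ by discarding points three times.

\smallskip
\emph{Step 1: blocks and tubes.} Take grids of sides $\sigma$ and $\rho$ in the ambient Euclidean space, and grids of side $\sigma^3$ in $\R^{d_u}$ and $\R^{d_s}$. Discard $y$ in each of the following cases:
\begin{itemize}
\item $f^iy$ is within $\sigma^2$ of the boundary of its $\sigma$-cube, for some $|i|\le n$;
\item $y$ is within $3\rho^2$ of the boundary of its $\rho$-cube;
\item $u(f^ky)$ or $s(f^{-k}y)$ is within $2\sigma^4$ of the boundary of its $\sigma^3$-cube.
\end{itemize}
For suitable translates of the grids, this removes measure $O(n\sigma)$.

A \emph{block} is a class of remaining points which lie in the same $\rho$-cube and visit the same $\sigma$-cubes at the times $|i|\le n$. By \eqref{e:close}, the plaques of the points of a block are $\lesssim\rho^4$ apart. Fix a point $x_0$ in each block.

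The \emph{forward tube} of a point $y$ of the block is the set of points $\Psi(a,z,s)$, where $a$ is in the $\sigma^3$-cube of $u(f^ky)$ and $(z,s)$ is within $\rho^{1/4}$ of $(z,s)(x_0)$. By Lemma \ref{l:bvp}, two forward tubes of a block are equal or disjoint. Give the tube $\tau$ the mass $\alpha(\tau)=\sigma^{3d_u}/\Theta(y)$, with $\Theta$ as in \eqref{e:dist} for some such $y$. Define the backward tubes $\tau'$ and their masses $\beta(\tau')$ symmetrically.

Normalize the labels on $cs$-plaques at $s=s(x_0)$, and those on $cu$-plaques at $u=u(x_0)$. All the plaques of one tube agree up to $\rho^N$. So each pair $(\tau,\tau')$ defines a transition map $g_{\tau\tau'}$ from $cs$-labels to $cu$-labels, up to an error $\lesssim\rho^N$.

Change the labels so that $x_0$ has label $0$ and its transition map is the identity. Then all $g_{\tau\tau'}$ are within $\rho^3$ of the identity in $C^1$. Outside the ball of radius $\rho^{1/3}$ we extend them to diffeomorphisms of $\R^{d_c}$ with the same property. Let $\pi_{\tau\tau'}$ be the associated unitary composition operators on $L^2(\R^{d_c})$.

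On $\tau\cap\tau'$ we use as coordinates $a=u\circ f^k$, $b=s\circ f^{-k}$ and the $cu$-label $\zeta$. By \eqref{e:dist},
\begin{equation}\label{e:product}
dm=(1+O(\sigma))\,\alpha(\tau)\beta(\tau')\,d\bar a\,d\bar b\,d\zeta .
\end{equation}
Here $d\bar a$ and $d\bar b$ are the normalized measures on the cubes, and $d\zeta$ is a multiple of Lebesgue measure which depends only on the block.

The two plaques of $x_0$ meet along a disk parametrized by $\zeta$. Let $Z$ be the set of labels of those points of this disk which lie in the $\rho$-cube, at distance at least $2\rho^2$ from its boundary. Define $Z^+$ in the same way with $\rho^2$. Let $Z^{++}$ be the ball of radius $\rho/\sigma$.

As the block and the pair of tubes vary, the sets $\tau\cap\tau'\cap\{\zeta\in Z^+\}$ are disjoint. The sets $\tau\cap\tau'\cap\{\zeta\in Z^{++}\}$ overlap at most $e^{O(\eps n)}$ times.

\smallskip
\emph{Step 2: fat measures.} By \eqref{e:cell}, the remaining points of a cell $I^u_n$ lie in one $\rho$-cube and visit the same $\sigma$-cubes at the times $-n\le i\le n-3\eps n$. So a cell meets at most $e^{C\eps n}$ blocks, where $C$ depends only on $f$ and the embedding. Put $\gamma=e^{-2C\eps n}$.

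The forward tubes of a block cross $W^u(x_0)$ in disjoint sets, which follow $x_0$ up to time $n$. So their total mass is $\lesssim e^{-\lambda^un}$. Say that a cell \emph{represents} $\tau$ if the points of the block which lie in this cell and in $\tau$ have leaf volume at least $\gamma\alpha(\tau)$.

Choose successively disjoint families $A_1,A_2,\dots$ of forward tubes, each represented by a single cell and of mass at least $\gamma e^{-\lambda^un}$. The process stops after $\lesssim\gamma^{-1}$ steps. In any cell, the points of the block whose tubes were not chosen then have conditional measure $\lesssim\gamma$. Discard these points. In the same way construct families $B_j$ of backward tubes. The measure discarded is $\lesssim\gamma^{1/2}$.

Spread the mass of each tube of $A_i$ uniformly over its points in the representing cell, and normalize. The resulting measure has density $\lesssim\gamma^{-2}$, so it is $u$-fat. Likewise $B_j$ gives an $s$-fat measure.

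Let $x$ have its forward tube in $A_i$. Discard $x$ if the points of $I^u_n(x)$ which lie in the same block and have their tubes in $A_i$ form a set of conditional measure less than $\gamma^2$. Do the same with stable cells. This again removes measure $\lesssim\gamma^{1/2}$. What remains is $\mathcal Y'$.

Let $B_{ij}\subset B_j$ consist of the backward tubes of those points of $\mathcal Y'$ in the block whose forward tubes belong to $A_i$. For $\tau'\in B_{ij}$, apply Definition \ref{d:span} at such a point. Then use naturality to replace all the points involved by representatives of their tubes. We conclude that Lemma \ref{l:prod} applies to the fat measures of $A_i$ and $B_j$, with a representative of $\tau'$ as base point.

\smallskip
\emph{Step 3: reduction to the labels.} Let $w(b,\zeta)$ be the point of $\tau'$ with $u=u(x_0)$ and the given $b$ and $\zeta$. Let $\bar\phi_{\tau'}(\zeta)$ be the integral of $\bar\phi(f^{-k}w(b,\zeta))$ with respect to $d\bar b$. Define $\phi_{\tau'}$ in the same way, but omit those $b$ which are within $\sigma^4$ of the boundary of the cube. Define $\psi_\tau$ symmetrically, using $f^k$ and the whole cube.

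Leaves contract by a factor $\lesssim e^{-4k}$, and all the functions are nonnegative. So by \eqref{e:product} the integral in the proposition is at most $O(\rho)$ plus $1+O(\sigma)$ times
\begin{equation}\label{e:sum}
\sum_{\text{blocks}}\ \sum_{i,j}\ \sum_{\tau\in A_i,\ \tau'\in B_{ij}}\alpha(\tau)\beta(\tau')\,\langle\pi_{\tau\tau'}\phi_{\tau'},1_Z\psi_\tau\rangle .
\end{equation}
Let $S$ be convolution in $\zeta$ with a smooth probability kernel at scale $r^{1/2}=\rho^{K+4}$. We split $\phi_{\tau'}=S\phi_{\tau'}+(1-S)\phi_{\tau'}$.

\smallskip
\emph{Step 4: the smooth part.} The points $f^{-k}w(b,\zeta)$ lie on one $cs$-plaque of length $k$. On it, $(b,\zeta)$ are coordinates with bounds $\lesssim1$. Apply the relation $\phi\preceq\bar\phi$ to the level sets of the kernel of $S$. We find that $S\phi_{\tau'}$ is at most the convolution of $\bar\phi_{\tau'}$ with a kernel of mass $1+O(\sigma)$ and radius $O(r^{1/2})$.

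Now use Young's inequality, the Cauchy--Schwarz inequality, \eqref{e:product}, and the disjointness from Step 1. The smooth part contributes at most $(1+O(\sigma))\|\bar\phi\|_2\|\psi\|_2+O(\rho)$ to \eqref{e:sum}.

\smallskip
\emph{Step 5: the oscillating part.} Fix a block and a pair $i,j$. Normalize the measures on $A_i$, $B_j$ and $Z^{++}$ to have mass $1$. Multiply $\phi_{\tau'}$ by a smooth cutoff which is supported in $Z^{++}$ and equals $1$ on the ball of half its radius. This does not affect \eqref{e:sum}. Put $F_{\tau'}=(1-S)\phi_{\tau'}$ for $\tau'\in B_{ij}$, and $F_{\tau'}=0$ on the rest of $B_j$.

Define
\[
Q_{\tau''\tau'}=\E_{\tau\in A_i}\,\pi_{\tau\tau''}^*\pi_{\tau\tau'},\qquad R_{\tau'}=\E_{\tau''\in B_j}\,Q_{\tau''\tau'}^*Q_{\tau''\tau'} .
\]
Then $0\le R_{\tau'}\le1$. Expanding the square and applying Cauchy--Schwarz,
\begin{equation}\label{e:TT}
\E_\tau\big\|\E_{\tau'}\pi_{\tau\tau'}F_{\tau'}\big\|^2\le\big(\E_{\tau'}\langle R_{\tau'}F_{\tau'},F_{\tau'}\rangle\big)^{1/2}\big(\E_{\tau'}\|F_{\tau'}\|^2\big)^{1/2}.
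\end{equation}

The operator $R_{\tau'}$ is the average of the unitary operators of the holonomies $\cH$ based at $\tau'$. Their Jacobians are $1+O(\rho^2)$. So \eqref{e:exp} and Lemma \ref{l:prod} describe $R_{\tau'}^J$, after a change of labels with bounds $\lesssim1$.

We can write $F_{\tau'}=\rho^{K+4}\sum_l\partial_lF_l$ with $\|F_l\|=O(\|\phi_{\tau'}\|)$. Lemma \ref{l:prod} then gives
\[
\langle R_{\tau'}^JF_{\tau'},F_{\tau'}\rangle\lesssim\rho\,(1+\|\phi_{\tau'}\|^2).
\]
By H\"older's inequality for the spectral measure,
\[
\langle R_{\tau'}F_{\tau'},F_{\tau'}\rangle\lesssim\rho^{1/J}(1+\|\phi_{\tau'}\|^2).
\]
Insert this in \eqref{e:TT}. Sum over $i,j$ and the blocks, using Cauchy--Schwarz, \eqref{e:product} and the overlap bound. The oscillating part contributes at most
\[
\rho^{1/(4J)}e^{O(\eps n)}(1+\|\phi\|_2)(1+\|\psi\|_2).
\]
Since $\eps\ll1/J$, the proposition follows.
\end{proof}

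\section{Proofs of the main results}

\subsection{Spanning implies the Bernoulli property}

\begin{proposition}\label{p:bern}
If $f$ is $K$-spanning for some $N\ge10N_1$, then $f$ is Bernoulli.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be a finite partition with piecewise smooth boundary, and let $\delta>0$ be small. By the Borel--Cantelli lemma, typical backward orbits approach $\partial\mathcal A$ only subexponentially. So there are a Pesin set $G$, with $m(G)>1-\delta/2$, and $\varrho_0>0$ with the following property. For $x\in G$, the disk $W^u_{\varrho_0}(x)$ lies in one atom of $\bigvee_{i\ge0}f^i\mathcal A$.

Fix $\eta>0$, much smaller than $c_*/(dK)$. Starting from a large $n_0$ and from $t_0=0$, put
\[
n_{j+1}=\lceil(1+\eta)n_j\rceil,\qquad r_j=e^{-(2K+8)n_j},\qquad t_{j+1}=t_j+2Nn_j .
\]
Then $t_j=O(n_j)$. So we can choose $C_*$ such that the set $\mathcal Y_j=f^{t_j+Nn_j}G$ consists of regular points for $n=n_j$.

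Let $G'$ be the set of $x\in G$ such that $f^{t_j+Nn_j}x\in\mathcal Y'_j$ for every $j$. The losses in Proposition \ref{p:main} are summable, so $m(G')>1-\delta$ if $n_0$ is large.

Let $A$ be an atom of $\bigvee_{T_1}^{T_2}f^i\mathcal A$, with $T_1\ge0$, and let $\nu=m(\cdot|A)$. For $i=1,2$, let $\Omega^i_j$ be the union of the unstable disks of radius $i\,r_j^{1/2}$ centered at the points of $f^{t_j}(A\cap G')$. Put
\[
\nu^i_j=\frac{m|_{\Omega^i_j}}{m(A)},\qquad\mathcal E_j=\|P_{r_j}\nu^2_j\|_2 .
\]
We have $\nu_0^2\le\nu$. By the Kolmogorov property, $\nu$ is weakly close to $m$ for most atoms when $T_1$ is large. So for large $T_1$ and $O(\sqrt\delta)$-almost every atom,
\begin{equation}\label{e:start}
\mathcal E_0\le1+\delta,\qquad\nu(G')\ge1-\sqrt\delta .
\end{equation}
Fix such an atom.

\smallskip
\emph{Step 1: equidistribution at exponentially small scales.} We claim that
\begin{equation}\label{e:rec}
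\mathcal E_j\le2\quad\Longrightarrow\quad\mathcal E_{j+1}\le\mathcal E_j+e^{-cn_j}.
\end{equation}
Write $n=n_j$, $k=Nn$, $r=r_j$, $r'=r_{j+1}$ and $r''=e^{-\eta n}r'$. Put
\[
\phi=P_{r''}\nu^1_j,\qquad\bar\phi=P_r\nu^2_j.
\]
The bounds on the kernels give $\phi\le C(r/r'')^d\bar\phi$. By the choice of $\eta$, it follows that $\|\phi\|_2\le e^{c_*n/2}$.

We also have $\phi\preceq\bar\phi$. To see this, disintegrate along unstable manifolds. The integral of $\phi$ over a subset $E$ of a plaque is an average, over $|v|\le r''$, of the crossings of $E$ by the leaves of $\tau_v\Omega^1_j$. Each crossing is weighted by the conditional density and by the inverse of a transversality factor, which is $\gtrsim1$ by \eqref{e:holder}. Replace $v$ by any $v'$ with $|v'|\le r$. Each crossing moves by $\lesssim r$, and its weight changes by a factor $1+O(r^{1/2})$. It thus becomes a crossing of $E^+$ by a leaf of $\tau_{v'}\Omega_j^2$. Averaging over $v'$ gives $\phi\preceq\bar\phi$.

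Let $g\ge0$ have $\|g\|_2=1$. For a suitable constant $C$, the function
\[
\psi=P^*_{r'}g+Ce^{-\eta n/2}P^*_{Cr'}g
\]
satisfies $\psi(y')\ge P^*_{r'}g(y)$ whenever $d(y,y')\le e^{-\eta n/2}r'$. Its norm is at most $1+Ce^{-\eta n/2}$.

Apply Lemma \ref{l:match} to $\Omega=f^{-2k}\Omega^2_{j+1}$, with time $2k$ and $|v|\le r''$. We have $h_v\Omega\subset\Omega^1_j$ and $f^k\tau_vh_v\Omega\subset\hat{\mathcal Y}_j$. Averaging over $v$ gives
\[
\int P^*_{r'}g\,d\nu^2_{j+1}\le(1+e^{-cn})\int_{\hat{\mathcal Y}_j}(\phi\circ f^{-k})(\psi\circ f^k)\,dm .
\]
Apply Proposition \ref{p:main} and take the supremum over $g$. This proves \eqref{e:rec}.

For large $n_0$ we conclude that $\mathcal E_j\le1+2\delta$ for all $j$. The mass of $\nu^2_j$ is at least $1-\sqrt\delta$, by \eqref{e:start}. Hence
\begin{equation}\label{e:equi}
\|P_{r_j}\nu^2_j-1\|_2=O(\delta^{1/4})\qquad\text{for every }j.
\end{equation}

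\smallskip
\emph{Step 2: the coupling.} Let $l\ge t_1/\delta$, and choose $j\geq 1$ with $t_j\le\delta l<t_{j+1}$. Then $l=O(n_j)$, with a constant depending on $\delta$. Apply Lemma \ref{l:match} to $f^{t_j}(A\cap G')$, with time $l-t_j$, and choose $v$ at random as in the definition of $P_{r_j}$.

The map $w\mapsto\tau_vh_vw$ couples $f^{t_j}_*(1_{G'}\nu)$ with a measure which is at most $(1+e^{-cn_j})P_{r_j}\nu^2_j$. Coupled orbits stay within distance $\lesssim r_j$ for time $l-t_j$. By \eqref{e:equi}, after removing mass $O(\delta^{1/4})$, the second marginal is dominated by $m$. Pull back by $f^{t_j}$ and complete arbitrarily to a coupling of $\nu$ and $m$.

Under this coupling, except with probability $O(\delta^{1/4})$, the two orbits are $r_0^{1/2}$-close at all times between $t_j$ and $l$. At such a time they lie in different elements of $\mathcal A$ only if the second one is $r_0^{1/2}$-close to $\partial\mathcal A$. This has probability at most $\delta$ if $n_0$ is large. So the expected proportion of disagreements is $O(\delta^{1/4})$.

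For $l<t_1/\delta$, the required coupling exists by the Kolmogorov property when $T_1$ is large. Thus $\mathcal A$ is VWB, and $f$ is Bernoulli.
\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}

Suppose that $f$ is not Bernoulli. Given $N_0$, take $K$ from Proposition \ref{p:dich}, and then take $N$ large. Proposition \ref{p:bern} excludes case (i). So case (ii) holds for every $N_0$. By Lemma \ref{l:journe}, $f$ is formally integrable. This proves Theorem \ref{A}.

In dimension three $d_c=1$, since $E^u$ and $E^s$ are nontrivial and $f$ is not Bernoulli. Whenever $d_c=1$, the submanifold $\cL$ is the point $0$. The sets $S_a$ and $S'_b$ in the proof of Lemma \ref{l:journe} are then the Taylor approximations of $W^s(a)$ and $W^u(b)$. They meet, up to $O(\varrho^{N_0})$, on the intersection of the two plaques. This happens within distance $C\varrho$ of $x$, where $C$ depends only on the angles at $x$. Since $a$ and $b$ belong to $G$ with probability tending to $1$, Theorem \ref{B} follows. \qed

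\subsection{Proof of Corollary \ref{C}}

Let $x$ be a typical point near the one where the brackets span, and let $P$ be flat of order $N$ at $x$. With probability tending to $1$, the restriction of $P$ to each of the two disks of the path which meet at $x_k$ is at most $\varrho^N$ on most of the disk. By Taylor's formula, its derivative on these disks is $O(\varrho^{N-1})$.

If $Y$ is one of the given fields, it follows that $YP$ is flat of order $N-2$. A function which is flat of positive order vanishes at $x$. By induction, $dP(x)$ annihilates all brackets of length less than $N/2$. So $dP(x)=0$ for large $N$. Hence $f$ is not formally integrable, and Theorem \ref{A} applies.

Finally, suppose that $\dim M=3$ and that $f$ preserves a contact structure $\ker\omega$. Write $f^*\omega=\pm g\,\omega$ with $g>0$. The volume $|\omega\wedge d\omega|$ is multiplied by $g^2$, so $\log g$ is a coboundary. Hence the exponent on $TM/\ker\omega$ is zero, and $\ker\omega=E^u\oplus E^s$ almost everywhere. The sections of $\ker\omega$ satisfy the bracket condition. \qed

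\end{document}
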